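# Validating Binary XML Documents in the Streaming Model: the Square-Root Bound and Hyperlinear Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the memory needed to validate a well-formed XML document, encoding a binary tree with $N$ nodes, against a fixed DTD. Konrad and Magniez gave a one-pass algorithm with space $O(\sqrt{N\log N})$ and conjectured that $p$ passes require space $\Omega(\sqrt N/p)$. We prove this conjecture, also for randomized algorithms, with a DTD on two labels that forbids a single pattern.

We also determine exactly which DTDs are this hard. We associate a finitely presented group with each DTD, and an element of this group with each forbidden pattern. If one of these elements is trivial in every hyperlinear quotient, then $p$ passes require space $\Omega(\sqrt N/p)$, and three passes achieve $O(\sqrt N)$. Otherwise four passes and space $\eta\sqrt N$ suffice for every $\eta>0$.

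Every finitely presented group occurs, up to a free factor. As a consequence, it is undecidable which of the two cases holds.

## 1 Introduction

Large XML documents are often processed as they arrive, and the first task is usually to validate them against a Document Type Definition (DTD). Segoufin and Vianu [14] asked how much memory this takes for a given DTD, when the document is known to be well-formed. Their work, and that of Segoufin and Sirangelo [13], concentrates on constant memory.

Konrad and Magniez [9] studied the other end of the scale. With nodes of degree three, $p$ passes may require space $\Omega(N/p)$. For binary trees, they showed that one pass and space $O(\sqrt{N\log N})$ suffice, and that a second pass in reverse direction brings the space down to $O(\log^2N)$. They conjectured that $p$ forward passes require space $\Omega(\sqrt N/p)$. This bound is known for checking well-formedness [11, 7, 4], but those proofs say nothing about documents that are promised to be well-formed. We know of no earlier polynomial lower bound for validating binary trees.

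The difficulty is that the validity of a node involves three labels: its own and those of its two children. Each pair of them is adjacent somewhere in the stream, but the three may never be seen together. This resembles three-party number-on-the-forehead disjointness, for which the best randomized lower bound we know is only the square root of the input size [15]. The pairs can also be surprisingly useful. We will see that the hard DTD proposed in [9] is validated by a single counter.

Our main result, **Corollary 1**, says that the power of these pairs is governed by a group $\Gamma_D$. It has one generator for each pair of adjacent labels, and one relation for each valid recursive triple of labels. An invalid triple is *detectable* if some unitary matrices almost satisfy all relations while clearly violating the relation of that triple. Equivalently, the triple survives in a hyperlinear quotient of $\Gamma_D$. Hyperlinear groups are the subject of the group version of Connes' embedding problem [3].

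In Section 3 we show that three passes and space $O(\sqrt N)$ suffice for every DTD (**Theorem 1**). If all invalid triples are detectable, then four passes and space $\eta\sqrt N$ suffice for every $\eta>0$ (**Theorem 2**). In Section 4 we prove the converse: one undetectable invalid triple forces space $\Omega(\sqrt N/p)$ (**Theorem 3**). The proof extracts unitary matrices from an arbitrary classical algorithm, by tracking a von Neumann entropy along the stream.

In Section 5 we deduce the conjecture (**Corollary 2**) and show that all finitely presented groups occur (**Theorem 4**). Hardness is therefore undecidable. Together with the recent construction of a non-hyperlinear group [1], this also gives a hard DTD in which no invalid triple is a consequence of the valid ones (**Corollary 3**).

We use several earlier ideas. Our algorithms start from the top-down and bottom-up verifications of [9], and the nested shape of our hard instances comes from [11, 9]. Finite groups were brought into constant-memory validation in [13]. Lohrey, Lück, Thumm and Xochitemol [10] observed that sofic approximations give streaming algorithms for word problems. Lemma 3 is a standard argument of Connes [6], used in a similar way for nonlocal games in [16].

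We leave open the classification for a single pass and for unranked trees, and the question of how far below $\sqrt N$ the space can go in the detectable case.

## 2 Preliminaries

### 2.1 Streaming model

A $p$-pass algorithm reads its input $p$ times from left to right, without auxiliary streams. It knows the input length, may be randomized, and errs with probability at most $1/3$. Its *space* is the maximal number of bits it uses on documents with at most $N$ nodes. Our lower bound also allows free random bits, and arbitrary transitions depending on the pass and the position. The DTD is fixed, and constants may depend on it.

### 2.2 XML documents

We consider trees labeled by a finite alphabet $\Sigma$, in which every node has zero or two children. The input is the sequence $\mathrm{XML}(t)$ of opening tags $v$ and closing tags $\bar v$ of such a tree $t$, in depth-first order.

The *triple* of an inner node is $(v,l,r)$, where $v$ is its label and $l,r$ are the labels of its left and right child. The node gives rise to three pairs of consecutive tags: its *opening event* $v\,l$, its *middle event* $\bar l\,r$, and its *closing event* $\bar r\,\bar v$. An event takes place at its second tag.

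On binary trees, a DTD $D$ amounts to a root label, a set of labels allowed at leaves, and a set of *valid* triples. A tree is *locally valid* if all its leaves and triples are allowed. It is *valid* if it also has the prescribed root label. A label that occurs in no valid tree can be rejected on sight, so we assume that there is none.

The *graph* of $D$ has arcs $v\to l$ and $v\to r$ for each valid triple $(v,l,r)$. A *component* is a strongly connected component of this graph. A triple is *recursive* if it is valid and its three labels lie in one component.

### 2.3 The group of a DTD

**Definition 1.** The group $\Gamma_D$ has generators $a_{vl},b_{lr},c_{vr}$ for $v,l,r\in\Sigma$. For a triple $\tau=(v,l,r)$, put
$$w_\tau=a_{vl}\,b_{lr}\,c_{vr}.$$
The relations of $\Gamma_D$ are $w_\tau=1$ for all recursive triples $\tau$.

For a $d\times d$ matrix, let $\|M\|_F$ be the Frobenius norm and $\|M\|_{\rm hs}=\|M\|_F/\sqrt d$.

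**Definition 2.** An *$\varepsilon$-representation* assigns unitary matrices of a common size to the generators, so that $\|w_\tau-I\|_{\rm hs}\le\varepsilon$ for all recursive $\tau$. A triple $\tau$ is *detectable* if there is $\delta>0$ such that, for every $\varepsilon>0$, some $\varepsilon$-representation has $\|w_\tau-I\|_{\rm hs}\ge\delta$.

A countable group is *hyperlinear* if it embeds in a metric ultraproduct of unitary groups with the norms $\|\cdot\|_{\rm hs}$. Thus $\tau$ is detectable if and only if $w_\tau$ is nontrivial in some hyperlinear quotient of $\Gamma_D$.

Let $\sim_1$ be the equivalence relation on generators generated by $a_{vl}\sim_1b_{lr}$ for recursive $(v,l,r)$. Define $\sim_2$ in the same way from $b_{lr}\sim_2c_{vr}$.

**Fact 1.** *If $(v,l,r)$ is not detectable, then $a_{vl}\sim_1b_{lr}$ and $b_{lr}\sim_2c_{vr}$. In particular, each of these three generators occurs in a relation, and $v,l,r$ lie in one component.*

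*Proof.* If $a_{vl}\not\sim_1b_{lr}$, send the $\sim_1$-class of $a_{vl}$ to $-1$ and all other generators to $1$. All relations hold, and $w_{(v,l,r)}=-1$. The argument for $\sim_2$ uses the class of $c_{vr}$. ∎

## 3 Algorithms

### 3.1 Critical nodes

Let $K=\Theta(\sqrt N)$ be a parameter. Cut the stream into $J=O(N^{1/4})$ blocks of $\ell=\lceil N^{3/4}\rceil$ tags, and put $M=\lceil\ell/K\rceil+1$.

For blocks $i<j$, the nodes opened in block $i$ and closed in block $j$, if there are any, form a downward path. We call it a *chain*. The pairs $(i,j)$ of different chains do not cross, so there are at most $2J$ chains. The *descent* of a chain runs from the opening tag of its top node to that of its lowest node. Its *ascent* runs from the closing tag of its lowest node to that of its top node. All descents and ascents are disjoint, and each lies within one block.

Two preliminary passes locate them, using space $O(J\log N)$. The first records the minimal depth and the final depth in each block, which determine the range of depths of each chain. The second finds the positions: a node of the chain $(i,j)$ is the last node of its depth opened in block $i$, and the first one closed in block $j$.

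All later passes run the following routine.

**Algorithm 1 (direct verifications).**

1. Check the root and the leaves. Check that each parent–child pair of labels is an arc of the graph of $D$.
2. Keep a window with the labels of the deepest open nodes. When it exceeds $K$ labels, discard the oldest.
3. If the label of a node and that of its left child lie in different components, also keep the label and depth of the node until its middle event.
4. At a middle event, call the node *remembered* if line 2 or 3 provides its label, and in that case check its triple. Otherwise push its depth and the pair $(l,r)$ on a stack.
5. At the closing event of a node that is on the stack, check its triple and pop it. Empty the stack at each block boundary.
6. Check the lowest node of each chain by keeping its labels until it closes.

A node of a chain is *critical* if it is not remembered and the chain continues with its right child.

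**Lemma 1.** *Algorithm 1 uses space $O(K+N^{1/4}\log N)$ and checks all nodes that are not critical. A chain has at most $M$ critical nodes, and they are on the stack at the end of its descent. If line 1 does not reject, at most $|\Sigma|$ of them have a triple that is valid but not recursive.*

*Proof.* A root-to-leaf path changes component fewer than $|\Sigma|$ times, so line 3 keeps fewer than $|\Sigma|$ nodes. A node that is not remembered has at least $K$ nodes in its left subtree. The nodes on the stack have disjoint left subtrees, and all but one of these subtrees lie in the current block. So the stack has at most $M$ entries.

If an inner node is not checked, then it is not remembered, and its middle and closing events lie in different blocks. It therefore belongs to a chain. By line 6 it is not the lowest node. The chain cannot continue with its left child, since the middle event would then lie in the ascent. So the node is critical.

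The middle event of a critical node lies in the descent, and the node is still open at the end of the descent. This gives the second claim. Finally, for a critical node the labels $v$ and $l$ lie in one component. If its triple is valid but not recursive, the chain changes component at this node. ∎

### 3.2 Products along a chain

Assign to the generators arbitrary elements of some group. Fix a chain and a set $\Delta$ of depths. Consider the nodes of the chain with depth in $\Delta$, other than its lowest node. Define two products over these nodes, from top to bottom, with the following factors.

| Node | Factor in $Y_\Delta$ | Factor in $Y'_\Delta$ |
|---|---|---|
| the chain continues left | $a_{vl}$ | $a_{vl}$ |
| the chain continues right, remembered | $c_{vr}^{-1}$ | $c_{vr}^{-1}$ |
| critical | $a_{vl}b_{lr}$ | $c_{vr}^{-1}$ |

**Lemma 2.** *Alongside Algorithm 1, one can compute $Y_\Delta$ during the descent and $Y'_\Delta$ during the ascent, storing one group element and $O(\log N)$ further bits.*

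*Proof.* In the descent, consider the inner nodes opened in it that have depth in $\Delta$. At their three events, multiply on the right by

- $a_{vl}$, then $a_{vl}^{-1}c_{vr}^{-1}$, then $c_{vr}$, if the node is remembered;
- $a_{vl}$, then $b_{lr}$, then $(a_{vl}b_{lr})^{-1}$, otherwise.

In the second case the stack provides $l$ at the closing event. By induction, every completed subtree contributes the identity. What remains is $Y_\Delta$.

In the ascent, the tag following the closing tag of a chain node tells whether that node is a left or a right child. So the factor of its parent is known when the parent closes, and we multiply by it on the left. ∎

### 3.3 Three-pass algorithm

Let $F$ be the power of two with $4M\le F<8M$. A pairwise independent hash function splits the depths into $F$ *classes*.

To *test* a class $\Delta$ of a chain, identify $\Sigma$ with $\mathbb Z_{|\Sigma|}$ and assign $v$ to $a_{vl}$ and $0$ to the other generators. Then $Y_\Delta-Y'_\Delta$ is the sum of the labels of the critical nodes in $\Delta$. At the end of the descent, store $Y_\Delta$ and whether $\Delta$ contains exactly one critical node. If it does, store also the pair $(l,r)$ of that node. At the end of the ascent, recover its label $v$ and check the triple. A test keeps only $O(1)$ bits between descent and ascent.

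**Theorem 1.** *For every DTD, binary trees can be validated in three passes with space $O(\sqrt N)$.*

*Proof.* Take $K=\lceil\sqrt N\rceil$, and in the third pass test all classes of all chains. This takes $O(JF)=O(\sqrt N)$ bits. A valid document is always accepted. An invalid critical node is the only critical node of its chain in its class with probability at least $1-M/F\ge3/4$, and it is then found. ∎

### 3.4 Four-pass algorithm

We now use matrices to decide which classes are worth testing. Suppose that all invalid triples are detectable. By Fact 1, all non-recursive triples are then detectable. Bring the corresponding representations to a common size by tensoring with identities, and take their direct sum. This gives $\delta\in(0,1]$, depending only on $D$, such that for every $\varepsilon>0$ a single $\varepsilon$-representation has $\|w_\tau-I\|_{\rm hs}\ge\delta$ for all non-recursive $\tau$.

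Let $B$ be a constant power of two, and set
$$K=\lceil\sqrt{N/B}\,\rceil,\qquad\varepsilon=\delta/(4B^2).$$
Fix such an $\varepsilon$-representation. Its size does not depend on $N$. Group the $F$ classes into $C=F/B$ *bundles* of $B$ classes each. Let $R$ be a sufficiently large constant multiple of $1/\delta$.

**Algorithm 2.** After the two preliminary passes, run $R$ independent copies of the following in parallel, and reject if one of them rejects.

1. Draw the hash function and a standard complex Gaussian matrix $G$.
2. In pass 3, for each chain and each bundle $\Delta$, compute $Y_\Delta$ and store only the sign of $\mathrm{Re}\,\mathrm{tr}(G^*Y_\Delta)$. Raise an *alarm* for this chain and bundle if $Y'_\Delta$ gives the other sign.
3. Reject if there are more than $6RJM\varepsilon$ alarms.
4. In pass 4, test all classes in the bundles with an alarm, and all classes in the first bundle of each chain.

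Line 2 is random hyperplane hashing [5]. The probability of an alarm is the angle between the two matrices divided by $\pi$. It therefore lies between $\|Y_\Delta-Y'_\Delta\|_{\rm hs}/\pi$ and $\|Y_\Delta-Y'_\Delta\|_{\rm hs}/2$. Computing with $O(\log N)$ bits of precision changes this probability by $o(1)$.

**Theorem 2.** *If all invalid triples of $D$ are detectable, then for every $\eta>0$ there is a four-pass algorithm validating binary trees with space at most $\eta\sqrt N$ for all large $N$.*

*Proof.* The two products differ only at critical nodes. At a node with triple $\tau$, the two factors are at distance $\|w_\tau-I\|_{\rm hs}$. So if a bundle contains $j$ critical nodes, all recursive, then $\|Y_\Delta-Y'_\Delta\|_{\rm hs}\le j\varepsilon$. If it contains $j$ recursive ones and exactly one other, the distance is at least $\delta-j\varepsilon$.

*Valid documents.* By Lemma 1, the expected number of alarms in one copy is at most
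$$2J\big(M\varepsilon/2+|\Sigma|+o(M)\big)\le2JM\varepsilon .$$
By Markov's inequality, the probability that some copy rejects in line 3 is at most $1/3$. No other rejection is possible.

*Invalid documents.* Suppose that Algorithm 1 does not reject. Then some chain has $t\ge1$ invalid critical nodes.

Assume first that $t\le C/8$, and fix one of these nodes. For large $N$ the chain has at most $t+|\Sigma|\le C/4$ non-recursive critical nodes. Consider the following events, among the critical nodes of the chain:

- another non-recursive node lies in the bundle of the fixed node;
- another node lies in its class;
- more than $2B$ other nodes lie in its bundle.

Their probabilities are at most $1/4$, $1/4$ and $1/8$, the last because $M/C\le B/4$. If none occurs, the distance is at least $\delta-2B\varepsilon\ge\delta/2$. An alarm is then raised with probability $\Omega(\delta)$, and the copy rejects.

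If $t>C/8$, choose $C/8$ of the invalid nodes. Each lies in the first bundle and is alone in its class with probability at least $3/(4C)$. By inclusion–exclusion, this happens to one of them with probability at least $3/32-1/128$, and the copy rejects.

In both cases, one of the $R$ copies rejects with probability at least $2/3$.

*Space.* The matrices of the current chain take $O(C\log N)=o(\sqrt N)$ bits. The signs and alarms take $O(JC)=O(N/(KB))$ bits per copy. The tests take $O(BRJM\varepsilon+BJ)$ bits per copy. Together with the window, the total is $O(\sqrt{N/B})+o(\sqrt N)$, where the first constant does not depend on $B$. Take $B$ large. ∎

## 4 Lower bound

Throughout this section, $\tau^*=(v^*,l^*,r^*)$ is an invalid triple that is not detectable. By Fact 1 its labels lie in one component. Let $T$ be the set of recursive triples of this component, and fix a label $o$ in it.

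### 4.1 Hard instances

If the label $s'$ is reachable from $s$, fix words $\mathrm{dn}(s,s')$ and $\mathrm{up}(s,s')$ with the following property. For every locally valid tree $t$ with root label $s'$, the word $\mathrm{dn}(s,s')\,\mathrm{XML}(t)\,\mathrm{up}(s,s')$ encodes a locally valid tree with root label $s$. Let $\iota$ encode a fixed locally valid tree with root label $o$. Put
$$\alpha_{vl}=\mathrm{dn}(o,v)\,v\,\mathrm{dn}(l,o),\qquad\beta_{lr}=\mathrm{up}(l,o)\,\mathrm{dn}(r,o),\qquad\gamma_{vr}=\mathrm{up}(r,o)\,\bar v\,\mathrm{up}(o,v).$$
If $X$ and $X'$ encode locally valid trees with root label $o$, then $\alpha_{vl}X\beta_{lr}X'\gamma_{vr}$ encodes a tree with root label $o$. This tree is locally valid if and only if $(v,l,r)$ is valid.

We build paths from an alphabet $\Xi$ of *steps*. Each step $b$ has a word ${\downarrow}b$, read on the way down, and a word ${\uparrow}b$, read on the way up.

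- For each pair $(v,l)$ occurring in $T$, fix $r$ with $(v,l,r)\in T$. The *left step* $\mathsf L_{vl}$ has ${\downarrow}\mathsf L_{vl}=\alpha_{vl}$ and ${\uparrow}\mathsf L_{vl}=\beta_{lr}\,\iota\,\gamma_{vr}$.
- For each pair $(v,r)$ occurring in $T$, fix $l$ with $(v,l,r)\in T$. The *right step* $\mathsf R_{vr}$ has ${\downarrow}\mathsf R_{vr}=\alpha_{vl}\,\iota\,\beta_{lr}$ and ${\uparrow}\mathsf R_{vr}=\gamma_{vr}$.

By Fact 1, the steps $\mathsf L_{v^*l^*}$ and $\mathsf R_{v^*r^*}$ exist. For $x\in\Xi^n$, write ${\downarrow}x={\downarrow}x_1\cdots{\downarrow}x_n$ and ${\uparrow}x={\uparrow}x_n\cdots{\uparrow}x_1$.

A *segment* is given by a uniform *spine* $x\in\Xi^n$ and an independent *choice* $\omega=(k,\tau,y)$. Here $k\in[n]$ and $\tau=(v,l,r)\in T$ are uniform, and $y\in\Xi^{n-k}$ is uniform given $k$. If $x=u\,\mathsf R_{vr}\,z$ with $|u|=k-1$, put
$$X(x,\omega)={\downarrow}u\;\alpha_{vl}\;\big({\downarrow}y\;\iota\;{\uparrow}y\big)\;\beta_{lr}\;{\downarrow}z .$$
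Otherwise put $X(x,\omega)={\downarrow}x$. In both cases the segment is closed by ${\uparrow}x$, which does not depend on $\omega$. In the first case the segment begins with ${\downarrow}(u\,\mathsf L_{vl}\,y)$, so the position $k$ is not announced in advance.

Define $X^*(x,\omega)$ in the same way, with $\tau^*$ in place of $\tau$. Fix a right step $b_0$, and let $\mathcal E$ be the event that $k\ge2$, $x_{k-1}=b_0$ and $x_k=\mathsf R_{v^*r^*}$. For $n\ge2$, its probability is at least $\theta=1/(2|\Xi|^2)$.

The hard document consists of $n$ independent segments. With $s_0$ the root label, it is
$$\underbrace{\mathrm{dn}(s_0,o)\;X(x^1,\omega_1)\cdots X(x^n,\omega_n)}_{\text{first half}}\;\;\underbrace{\iota\;{\uparrow}x^n\cdots{\uparrow}x^1\;\mathrm{up}(s_0,o)}_{\text{second half}} .$$
It is valid and has $O(n^2)$ nodes. If $\mathcal E$ holds in segment $i$, replacing this segment by $X^*(x^i,\omega_i)$ gives an invalid document with the same second half.

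### 4.2 Preparation

We write $\|\cdot\|_1$ for the trace norm, $|M|=(M^*M)^{1/2}$, and $H$ for Shannon or von Neumann entropy. For a random density matrix $\rho_Y$, its Holevo information is $\chi=H(\mathbb E\rho_Y)-\mathbb E H(\rho_Y)$. We use the following known bounds, none of which depends on the dimension.

**Fact 2.**

1. *$\frac12\,\mathbb E\|\rho_Y-\mathbb E\rho_Y\|_1^2\le\chi\le H(Y)$* (see [17]).
2. *If $Y$ takes a bounded number of values and $\mathbb E\|\rho_Y-\rho\|_1\to0$ for some density matrices $\rho$, then $\chi\to0$* (Alicki and Fannes [2]).
3. *Density matrices satisfy $\|\rho^{1/2}-\rho'^{1/2}\|_F^2\le\|\rho-\rho'\|_1$* (Powers and Størmer [12]). *Hence $\big\||M|-|M'|\big\|_F^2\le2\|M-M'\|_F$ whenever $\|M\|_F=\|M'\|_F=1$.*

For sequences of matrices, $M\approx M'$ means $\|M-M'\|_F\to0$.

**Lemma 3.** *Consider a sequence of positive semidefinite matrices $\Lambda$ with $\|\Lambda\|_F=1$, each with an assignment of unitaries of the same size to the generators. Suppose that $U\Lambda\approx\Lambda U$ for every assigned unitary $U$, and that $w_\tau\Lambda\approx\Lambda$ for every recursive $\tau$. Then $w_{\tau^*}\Lambda\approx\Lambda$.*

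*Proof.* For $s>0$, let $P_s$ be the spectral projection of $\Lambda^2$ for the interval $(s,\infty)$. Then $\int P_s\,ds=\Lambda^2$. So $\nu(ds)=\mathrm{tr}P_s\,ds$ is a probability measure, and
$$\int\|MP_s\|_F^2\,ds=\|M\Lambda\|_F^2\quad\text{for every }M. \tag{1}$$
In an eigenbasis of $\Lambda$, with eigenvalues $\lambda_i$, the Cauchy–Schwarz inequality gives
$$\int\|UP_s-P_sU\|_F^2\,ds=\sum_{i,j}|U_{ij}|^2\,|\lambda_i^2-\lambda_j^2|\le2\|U\Lambda-\Lambda U\|_F .$$
Hence, outside a set of $\nu$-measure $o(1)$, all the numbers $\|UP_s-P_sU\|_F^2$ and $\|(w_\tau-I)P_s\|_F^2$, for recursive $\tau$, are $o(\mathrm{tr}P_s)$.

Fix such an $s$ and write $P=P_s$. Let $\tilde U$ be a unitary on the range of $P$ from a polar decomposition of $PUP$. The singular values $t_j\in[0,1]$ of $PUP$ on this range satisfy
$$\sum_j(1-t_j)^2\le\sum_j(1-t_j^2)=\|(I-P)UP\|_F^2 .$$
So $\|\tilde UP-UP\|_F^2=o(\mathrm{tr}P)$, and the same holds for products of three generators. The matrices $\tilde U$ thus form an $o(1)$-representation. Since $\tau^*$ is not detectable, $\|(w_{\tau^*}-I)P\|_F^2=o(\mathrm{tr}P)$.

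For the remaining $s$, this quantity is at most $4\,\mathrm{tr}P_s$. Now apply (1). ∎

### 4.3 One segment

Consider a deterministic automaton reading tags, and write $q\cdot X$ for the state reached from $q$ on the word $X$. In the next lemma, a vector $h(q)$ stands for the future behavior from state $q$. The lemma says that if this behavior essentially depends only on the spine for valid segments, then invalid segments lead to the same behavior.

**Lemma 4.** *For every $\delta>0$ there is $\eta>0$ with the following property. Let an automaton have at most $2^S$ states, with $1\le S\le\eta n$, and let $q_0$ be a state. Let $h$ map the states, and $\bar h$ map $\Xi^n$, to the unit ball of a Hilbert space. If*
$$\mathbb E\,\|h(q_0\cdot X(x,\omega))-\bar h(x)\|^2\le\eta,$$
*then*
$$\mathbb E\big[\mathbf 1_{\mathcal E}\,\|h(q_0\cdot X^*(x,\omega))-\bar h(x)\|^2\big]\le\delta .$$

*Proof.* Suppose not, and take a sequence of counterexamples with $\eta\to0$. Then $n\to\infty$. Append to each vector $\xi$ a coordinate $\sqrt{1-\|\xi\|^2}$. This decreases no distance, and it adds at most $2\|\xi-\xi'\|$ to a squared distance. So we may assume that all vectors are unit vectors, in a complex space of finite dimension.

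Call a nonnegative quantity depending on $k$ *negligible* if its average over $k\in[n]$ tends to $0$. All quantities below are bounded, so any fixed number of values of $k$ can be ignored.

For $u\in\Xi^t$, let $\psi_u$ be the function $z\mapsto\bar h(uz)$ on $\Xi^{n-t}$. It is a unit vector for the $L^2$ norm of the uniform measure. For $u\in\Xi^{k-1}$, $a\in\Xi$ and $y\in\Xi^{n-k}$, define the *view*
$$\sigma(u,a,y)=\big(q_0\cdot{\downarrow}(uay),\;y\big).$$
For a view $\sigma=(q,y)$, let $\varphi_{lr}(\sigma)$ be the unit vector $z\mapsto h(q\cdot\iota\,{\uparrow}y\,\beta_{lr}\,{\downarrow}z)$. By hypothesis, for every $(v,l,r)\in T$,
$$\mathbb E_{u,y}\,\big\|\varphi_{lr}(\sigma(u,\mathsf L_{vl},y))-\psi_{u\mathsf R_{vr}}\big\|^2\quad\text{is negligible.} \tag{2}$$

*Step 1: the view forgets the steps near position $k$.* Let $\xi=uay$ be uniform in $\Xi^n$, and let $q=q_0\cdot{\downarrow}\xi$. By the chain rule, $\sum_jI(q;\xi_j\mid\xi_{>j})\le S$. For fixed $W$, independence of the steps gives
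$$I(\sigma;\xi_{k-W}\cdots\xi_k)=\sum_{j=k-W}^kI(q;\xi_j\mid\xi_{>j}),$$
which is negligible. By Pinsker's inequality, we obtain:

(3) For every fixed $W$, conditioning on the last $W+1$ steps of $ua$ changes the distribution of $\sigma$ by a negligible amount in total variation.

*Step 2: appending a step almost preserves inner products.* The *tail* of a word over $\Xi$ is its suffix starting at the last right step, or the whole word if it has no right step. For a random unit vector $\psi$ and a random variable $Y$, write $H(\psi\mid Y)=\mathbb E_YH(\mathbb E[\psi\psi^*\mid Y])$. For uniform $x$, put
$$e_k=H\big(\psi_{x_{\le k}}\mid\mathrm{tail}(x_{\le k})\big),\qquad e'_k=H\big(\psi_{x_{\le k}}\mid\mathrm{tail}(x_{<k}),x_k\big).$$
Since $e_0=0$ and $e_n\ge0$,
$$\sum_{k=1}^n(e_{k-1}-e'_k)\le\sum_{k=1}^n(e_k-e'_k). \tag{4}$$

We first show that $e_k-e'_k$ is negligible. If $x_k$ is a left step, the two conditionings coincide. If $x_k$ is a right step $b=\mathsf R_{vr}$, the contribution is $H(\psi_{ub})-H(\psi_{ub}\mid\mathrm{tail}(u))$, with $u$ uniform in $\Xi^{k-1}$. Let $Y$ be the last $W$ steps of $u$. By Fact 2.1, this contribution is nonnegative and at most
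$$\big[H(\psi_{ub})-H(\psi_{ub}\mid Y)\big]+H(\mathrm{tail}(u)\mid Y). \tag{5}$$

Choose $l$ with $(v,l,r)\in T$. By (2) and (3), for each value of $Y$, the matrix $\mathbb E[\psi_{ub}\psi_{ub}^*\mid Y]$ is at negligible trace distance from $\mathbb E_\sigma[\varphi_{lr}(\sigma)\varphi_{lr}(\sigma)^*]$. The latter does not depend on $Y$. So for fixed $W$, the bracket in (5) is negligible by Fact 2.2.

A tail has bounded expected length, and hence bounded entropy. Moreover $Y$ determines the tail unless $Y$ consists of left steps only. So the last term of (5) is $O((1-1/|\Xi|)^W)$. As $W$ is arbitrary, $e_k-e'_k$ is negligible.

We now interpret the left side of (4). Fix a tail, and let $\mathcal U$ be the set of words $u\in\Xi^{k-1}$ with this tail. For $b\in\Xi$, consider the density matrix
$$\lambda_b=\frac1{|\mathcal U|}\big(\langle\psi_{ub},\psi_{u'b}\rangle\big)_{u,u'\in\mathcal U}.$$
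It has the same nonzero eigenvalues as $\mathbb E_{u\in\mathcal U}\,\psi_{ub}\psi_{ub}^*$. Since $\langle\psi_u,\psi_{u'}\rangle=\mathbb E_b\langle\psi_{ub},\psi_{u'b}\rangle$, the average $\mathbb E_b\lambda_b$ has the same nonzero eigenvalues as $\mathbb E_{u\in\mathcal U}\,\psi_u\psi_u^*$.

Therefore $e_{k-1}-e'_k$ is the Holevo information of $(\lambda_b)_{b\in\Xi}$, averaged over tails. It is nonnegative, and so it is negligible by (4). The tail $b_0$ has probability $1/|\Xi|$. By Fact 2.1, we obtain:

(6) For the tail $b_0$, the distances $\|\lambda_b-\lambda_{b'}\|_1$ are negligible.

*Step 3: matrices.* Let $\Omega$ be the set of pairs $(u,y)\in\Xi^{k-1}\times\Xi^{n-k}$ such that $u$ ends with $b_0$. As the conclusion of the lemma fails,
$$\mathbb E_{(u,y)\in\Omega}\big\|\varphi_{l^*r^*}(\sigma(u,\mathsf L_{v^*l^*},y))-\psi_{u\mathsf R_{v^*r^*}}\big\|^2\ge\delta/2 \tag{7}$$
for at least a fraction $\delta/8$ of the positions $k$. By Markov's inequality, we can choose such a $k$ in each counterexample so that the quantities in (2), in (3) for $W=1$, and in (6) all tend to $0$.

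Fix a step $a_0$. For a left step $\mathsf L_{vl}$, the maps $\sigma(\cdot,\mathsf L_{vl},\cdot)$ and $\sigma(\cdot,a_0,\cdot)$ have nearly the same distribution on $\Omega$, by (3). So there is a permutation $A_{vl}$ of $\Omega$ such that, for all but an $o(1)$ fraction of the pairs $(u,y)$,
$$\sigma(u,\mathsf L_{vl},y)=\sigma(u',a_0,y'),\qquad\text{where }(u',y')=A_{vl}(u,y).$$
We regard $A_{vl}$ as a permutation matrix. Define matrices with columns indexed by $\Omega$:

- column $(u,y)$ of $\Psi_{vr}$ is $|\Omega|^{-1/2}\,\psi_{u\mathsf R_{vr}}$;
- column $(u,y)$ of $\Phi_{lr}$ is $|\Omega|^{-1/2}\,\varphi_{lr}(\sigma(u,a_0,y))$.

They have Frobenius norm $1$. Pad them with zeros to make them square, and extend the $A_{vl}$ by the identity. By (2) and (7),
$$\Phi_{lr}A_{vl}\approx\Psi_{vr}\ \text{ for }(v,l,r)\in T,\qquad\Phi_{l^*r^*}A_{v^*l^*}\not\approx\Psi_{v^*r^*}. \tag{8}$$

Up to padding, $\Psi_{vr}^*\Psi_{vr}$ is the tensor product of $\lambda_{\mathsf R_{vr}}$ with a fixed rank-one projection. By (6) and Fact 2.3, there is a positive semidefinite $\Lambda$ with $\|\Lambda\|_F=1$ and $|\Psi_{vr}|\approx\Lambda$ for all right steps. Polar decompositions give unitaries $C_{vr}$ and $B_{lr}$ with
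$$\Psi_{vr}\approx C_{vr}\Lambda,\qquad\Phi_{lr}=B_{lr}|\Phi_{lr}| .$$
For $(v,l,r)\in T$ we have $\Phi_{lr}\approx C_{vr}\Lambda A_{vl}^*$. Applying Fact 2.3 to this relation and to its adjoint gives
$$|\Phi_{lr}|\approx A_{vl}\Lambda A_{vl}^*,\qquad B_{lr}|\Phi_{lr}|B_{lr}^*\approx C_{vr}\Lambda C_{vr}^* . \tag{9}$$
Hence $B_{lr}A_{vl}\Lambda\approx\Phi_{lr}A_{vl}\approx C_{vr}\Lambda$, that is,
$$A_{vl}^*B_{lr}^*C_{vr}\,\Lambda\approx\Lambda\qquad\text{for }(v,l,r)\in T. \tag{10}$$

*Step 4: the relation of $\tau^*$ follows.* Consider the generators that occur in relations from $T$. In each $\sim_1$-class containing a generator $a_{vl}$, choose one such generator and call its matrix $V=A_{vl}$. In each $\sim_2$-class containing a generator $c_{vr}$, choose one and call its matrix $V'=C_{vr}$.

By (9), all the matrices $A_{vl}\Lambda A_{vl}^*$ and $|\Phi_{lr}|$ belonging to one $\sim_1$-class are $\approx V\Lambda V^*$. Likewise, all the matrices $B_{lr}|\Phi_{lr}|B_{lr}^*$ and $C_{vr}\Lambda C_{vr}^*$ belonging to one $\sim_2$-class are $\approx V'\Lambda V'^*$. Assign
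$$a_{vl}\mapsto A_{vl}^*V,\qquad b_{lr}\mapsto V^*B_{lr}^*V',\qquad c_{vr}\mapsto V'^*C_{vr},$$
where $V$ and $V'$ belong to the classes of the generator in question. Assign $I$ to all other generators. Each of these unitaries $U$ satisfies $U\Lambda\approx\Lambda U$.

For $\tau\in T$ the factors $V$ and $V'$ cancel, so $w_\tau=A_{vl}^*B_{lr}^*C_{vr}$. By Fact 1 they also cancel for $\tau^*$. So Lemma 3 applies, and (10) holds for $\tau^*$ as well. Since $a_{v^*l^*}\sim_1b_{l^*r^*}$, the first relation in (9) also holds for $\tau^*$. Therefore
$$\Phi_{l^*r^*}A_{v^*l^*}\approx B_{l^*r^*}A_{v^*l^*}\Lambda\approx C_{v^*r^*}\Lambda\approx\Psi_{v^*r^*},$$
which contradicts (8). ∎

### 4.4 Many segments and many passes

It remains to find a segment to which Lemma 4 applies. With several passes, the second half of the document can pass information about the spines back to the first half. We get around this by choosing a state that maximizes a suitable norm, and the second half then drops out of the argument.

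**Theorem 3.** *If some invalid triple of $D$ is not detectable, then every randomized $p$-pass algorithm validating binary trees against $D$ uses space $\Omega(\sqrt N/p)$.*

*Proof.* Take $n=\Theta(\sqrt N)$ such that all documents of Section 4.1 have at most $N$ nodes. Let $\eta$ be given by Lemma 4 for $\delta=\theta/16$. Let $\varepsilon>0$ be a constant that is small in terms of $\eta$ and $\theta$.

Start from an algorithm with space $s$, and reduce its error to $\varepsilon$ by a constant number of parallel repetitions. Let $\mathcal D$ be the random hard document, and let $\mathcal D_i^*$ be the document with $X^*$ in segment $i$. Write $\mathcal E_i$ for the event $\mathcal E$ in segment $i$. Fix the random bits of the algorithm so that
$$\Pr[\mathcal D\text{ rejected}]+\frac1n\sum_i\Pr[\mathcal E_i\text{ and }\mathcal D_i^*\text{ accepted}]\le2\varepsilon. \tag{11}$$

*Transcripts.* The *transcript* of a run consists of the lengths of the two halves, the memory contents after each half in each pass, and the answer. A document has transcript $\pi$ if and only if each of its halves is consistent with $\pi$.

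Consistency of the first half is decided by a deterministic automaton $\mathcal A_\pi$. It runs the $p$ passes simultaneously, each from the memory content prescribed by $\pi$, and counts the tags. It accepts if the final contents and the length agree with $\pi$. The number of transcripts and the number of states are at most $2^S$, where $S=O(ps+\log N)$.

It suffices to derive a contradiction from $S\le\varepsilon^2n$. From here on, $O(\cdot)$ hides absolute constants.

*Costs.* Fix $\pi$. For a state $q$ of $\mathcal A_\pi$ and spines $z=(x^{i+1},\dots,x^n)$, let $g_i(q,z)$ be the probability, over $\omega_{i+1},\dots,\omega_n$, that $\mathcal A_\pi$ accepts the last $n-i$ segments from $q$. If segment $i$ has spine $x$ and choice $\omega$, and is read from state $q$, put
$$G^-=g_{i-1}(q,xz),\qquad G=g_i(q\cdot X(x,\omega),z),\qquad G^*=g_i(q\cdot X^*(x,\omega),z).$$
Its *cost* is
$$d_i(q,x,\omega,z)=\min\{1,|1-G^-/G|\}+\mathbf 1_{\mathcal E}\min\{1,G^*/G\}\in[0,2],$$
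with $d_i=0$ if $G=0$.

Evaluate these costs on $\mathcal D$, with its actual transcript $\Pi$ and the actual states of $\mathcal A_\Pi$. The second half depends only on the spines. So $G$ is the probability of this transcript given all spines and $\omega_1,\dots,\omega_i$, and $G^-$ is its probability given all spines and $\omega_1,\dots,\omega_{i-1}$.

The expectation of the first term of $d_i$ is therefore at most the expected $\ell_1$ distance between these two conditional distributions. By Pinsker's inequality and the chain rule, its average over $i$ is at most $\sqrt{2H(\Pi)/n}\le2\varepsilon$.

Similarly, $G^*$ is the conditional probability that $\mathcal D_i^*$ has the same transcript. Summing over accepting transcripts, the expectation of the second term on accepting runs is at most $\Pr[\mathcal E_i\text{ and }\mathcal D_i^*\text{ accepted}]$.

By (11), the expectation of $\sum_id_i$ on accepting runs is at most $4\varepsilon n$. By Markov's inequality, with probability at least $1/2$ the run accepts and
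$$\sum_id_i\le16\varepsilon n . \tag{12}$$

*An extremal state.* For each $\pi$, define $f_n=g_n$ and
$$f_{i-1}(q,xz)=\mathbb E_\omega\big[e^{-d_i(q,x,\omega,z)}\,f_i(q\cdot X(x,\omega),z)\big].$$
Then $0\le f_i\le g_i\le1$. Let $m_i=\max_q\|f_i(q,\cdot)\|$, with the $L^2$ norm over uniform $z$. By (12), there is a transcript $\pi$ for which $f_0$, at the state where the first segment starts, has average at least $2^{-S-1}e^{-16\varepsilon n}$. Fix this $\pi$. Then
$$e^{-18\varepsilon n}\le m_0\le m_1\le\dots\le m_n\le1,$$
so $m_{i-1}\ge e^{-18\varepsilon}m_i$ for some $i$. Fix this $i$, and a state $q$ attaining $m_{i-1}$.

For uniform $x$ and random $\omega$, consider the following functions of $z$:
$$d=d_i(q,x,\omega,\cdot),\qquad F=f_i(q\cdot X(x,\omega),\cdot)/m_i,\qquad\bar F_x=\mathbb E_\omega[e^{-d}F].$$
We have $\|F\|\le1$ always, while $\mathbb E\|\bar F_x\|^2=(m_{i-1}/m_i)^2\ge1-36\varepsilon$. Thus
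$$1-36\varepsilon\le\mathbb E\|\bar F_x\|^2\le\mathbb E\|e^{-d}F\|^2\le\mathbb E\|F\|^2\le1 .$$
The gap in the second inequality is $\mathbb E\|e^{-d}F-\bar F_x\|^2$. The gap in the third is $\mathbb E[(1-e^{-2d})F^2]$, where the expectation includes $z$. On $[0,2]$, the function $1-e^{-2d}$ is at least $d/3$ and at least $(1-e^{-d})^2$. Hence
$$\mathbb E\|F\|^2\ge1-O(\varepsilon),\qquad\mathbb E[dF^2]=O(\varepsilon),\qquad\mathbb E\|F-\bar F_x\|^2=O(\varepsilon). \tag{13}$$

*Applying Lemma 4.* For $t>0$ let $I(t)$ be the interval $[\ln t,\ln t+1]$, and let $I(0)=\emptyset$. Define square-integrable functions of $z$ and of a real variable $\zeta$:
$$h(q')(z,\zeta)=\frac{f_i(q',z)}{m_i}\,\mathbf 1[\zeta\in I(g_i(q',z))],\qquad\bar h(x)(z,\zeta)=\bar F_x(z)\,\mathbf 1[\zeta\in I(g_{i-1}(q,xz))].$$
They have norm at most $1$. Abbreviate $h=h(q\cdot X(x,\omega))$ and $h^*=h(q\cdot X^*(x,\omega))$.

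For $G>0$, the symmetric difference of $I(G)$ and $I(G^-)$ has measure $2\min\{1,|\ln(G^-/G)|\}\le4d$. So (13) gives $\mathbb E\|h-\bar h(x)\|^2=O(\varepsilon)$, which is at most $\eta$. Lemma 4, applied to $\mathcal A_\pi$ and the state $q$, yields
$$\mathbb E\big[\mathbf 1_{\mathcal E}\|h^*-h\|^2\big]\le2\delta+O(\varepsilon)=\theta/8+O(\varepsilon). \tag{14}$$

On the other hand, on $\mathcal E$ the intervals $I(G^*)$ and $I(G)$ can meet only if $G^*/G\ge1/e$, and then $d\ge1/e$. By the Cauchy–Schwarz inequality and (13),
$$\mathbb E\big[\mathbf 1_{\mathcal E}\langle h^*,h\rangle\big]\le\big(e\,\mathbb E[dF^2]\big)^{1/2}=O(\sqrt\varepsilon).$$
Since $\|h\|=\|F\|\le1$, (13) also gives $\mathbb E[\mathbf 1_{\mathcal E}\|h\|^2]\ge\theta-O(\varepsilon)$. The left side of (14) is therefore at least $\theta-O(\sqrt\varepsilon)$. For small $\varepsilon$ this is a contradiction. ∎

## 5 Consequences

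Theorems 1, 2 and 3 give the classification.

**Corollary 1.** *Let $D$ be a DTD on binary trees, and let $p\ge4$ be a constant. If $w_\tau$ is trivial in every hyperlinear quotient of $\Gamma_D$ for some invalid triple $\tau$, then randomized $p$-pass validation has space complexity $\Theta(\sqrt N)$. Otherwise, for every $\eta>0$, space $\eta\sqrt N$ suffices for all large $N$.*

The conjecture of [9] is the simplest case.

**Corollary 2.** *Let $D(0)=\epsilon\mid00\mid01\mid10\mid11$ and $D(1)=\epsilon\mid00\mid01\mid10$, with root label $0$. Every randomized $p$-pass algorithm validating binary trees against $D$ uses space $\Omega(\sqrt N/p)$.*

*Proof.* All triples except $(1,1,1)$ are recursive. For $(v,r)\ne(1,1)$, the relations give $a_{v0}b_{0r}=a_{v1}b_{1r}$, that is, $a_{v1}^{-1}a_{v0}=b_{1r}b_{0r}^{-1}$. Hence
$$a_{11}^{-1}a_{10}=b_{10}b_{00}^{-1}=a_{01}^{-1}a_{00}=b_{11}b_{01}^{-1}.$$
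So $a_{11}b_{11}=a_{10}b_{01}=c_{11}^{-1}$. Thus $w_{(1,1,1)}=1$ in $\Gamma_D$, and Theorem 3 applies. ∎

**Remark.** The DTD proposed as a hard instance in [9, Appendix B] forbids both $(0,0,0)$ and $(1,1,1)$ below the root. For bits $v,l,r$, the number
$$[v=l]+[l=r]+[v=r]-1$$
equals $2$ on these two triples and $0$ on the others. Each bracket can be evaluated at one of the three events of a node. Summing over the inner nodes below the root validates this DTD deterministically, in one pass and with space $O(\log N)$. Forbidding one pattern is thus exponentially harder than forbidding both.

Finally, we show that the criterion of Corollary 1 involves arbitrary groups.

**Theorem 4.** *Given a finite presentation of a group $G$ and a word $g$, one can compute a DTD $D$ and an invalid triple $\tau$ with the following properties.*

1. *$\Gamma_D$ is the free product of $G$ and a free group, and $w_\tau$ is conjugate to $g^{\pm1}$.*
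2. *All other invalid triples are detectable.*

*In particular, all invalid triples of $D$ are detectable if and only if $g$ is nontrivial in some hyperlinear quotient of $G$.*

*Proof.* Take the presentation complex of $G$ and attach one more disc along $g$. Triangulate it so that some closed triangle lies in the interior of this disc, and let $Z$ be the barycentric subdivision. The vertices of $Z$ have colors $0,1,2$, given by dimension. Each triangle has one vertex of each color, and any three pairwise adjacent vertices span a triangle. Let $\tau$ be a triangle of $Z$ lying in the interior of the new disc. Removing the interior of $\tau$ leaves a complex with fundamental group $G$, in which the boundary of $\tau$ represents a conjugate of $g^{\pm1}$.

The labels of $D$ are the vertices of $Z$ and an extra label $\bot$. All labels are allowed at leaves, and the root label is any vertex. The valid triples are the triangles other than $\tau$, listed by color, and the triples $(x,y,\bot)$ for all vertices $x,y$. The vertices then form one component, and the recursive triples are exactly the triangles other than $\tau$.

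Up to unused generators, $\Gamma_D$ is the fundamental group of the punctured complex with all its vertices identified. Identifying vertices only adds a free factor, which proves Item 1.

If a triple is not detectable, then by Fact 1 its labels are pairwise adjacent vertices of colors $0,1,2$. So it is a triangle, and it is either valid or equal to $\tau$. This proves Item 2.

The last claim follows because $G$ is a retract of $\Gamma_D$ and subgroups of hyperlinear groups are hyperlinear. ∎

**Corollary 3.**

1. *It is undecidable which case of Corollary 1 holds for a given DTD.*
2. *There is a DTD that requires space $\Omega(\sqrt N/p)$ although $w_\tau\ne1$ in $\Gamma_D$ for every invalid triple $\tau$.*

*Proof.* Kharlampovich [8] constructed a finitely presented solvable group $G$ with undecidable word problem. Solvable groups are hyperlinear [3]. So for this $G$, the DTD of Theorem 4 is in the hard case if and only if $g=1$. This proves Item 1.

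Alekseev, Liu and Thom [1] proved that a non-hyperlinear group exists. Hyperlinearity is preserved by direct limits, and residually hyperlinear groups are hyperlinear [3]. Hence some finitely presented group has an element $g\ne1$ that is trivial in all its hyperlinear quotients. Theorems 4 and 3 give Item 2. ∎
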